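\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\GG}{\mathbb{G}}
\renewcommand{\SS}{\mathbb{S}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
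\newcommand{\cB}{\mathcal{B}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\tH}{\widehat{H}}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\red}{red}

\title{Computing the $K(p-1)$-local Picard group at $p>3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $p>3$ be a prime and let $n=p-1$. We prove that the exotic Picard group $\kappa_n$ is elementary abelian of rank $1+\frac1{4n}\sum_{d\mid n}\varphi(2d)2^{n/d}$, and that all of it comes from the $J$-homomorphism. This determines the Picard group of the $K(n)$-local category.

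We also determine the exotic Picard group of $\mathrm E_n^{hN}$, where $N$ is the normalizer in $\GG_n$ of a subgroup of order $p$, and we show that the horizontal vanishing lines of Bobkova, Lachmann, Li, Lima, Stojanoska, and Zhang are sharp.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Hopkins' Picard group $\Pic_n$ consists of the invertible $K(n)$-local spectra at a prime $p$. It is studied through Morava $E$-theory $\E=\mathrm E_n$ and the action of the Morava stabilizer group $\GG=\GG_n$. Completed $\E$-homology defines a homomorphism
\[\varepsilon\colon\Pic_n\to\Pic_n^{alg}\]
to the group of invertible Morava modules, and its kernel $\kappa_n$ is the \emph{exotic} Picard group. For $p$ odd and $n\geq2$, Barthel, Schlank, Stapleton, and Weinstein \cite[Theorem A]{BSSW} proved that $\varepsilon$ is onto and that
\begin{equation}\label{eq:alg}
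\Pic_n^{alg}\cong\ZZ_p^2\times\ZZ/(2p^n-2).
\end{equation}
It remains to understand $\kappa_n$. The earlier results closest to ours are these:
\begin{itemize}
\item At $p=2$, one has $\kappa_1\cong\ZZ/2$ \cite{HMS94} and $\kappa_2\cong(\ZZ/8)^2\times(\ZZ/2)^3$ \cite{BBGHPS}.
\item At $p=3$, one has $\kappa_2\cong(\ZZ/3)^2$ \cite{GHMR}.
\item For $n=p-1$, the group $\kappa_n$ has an element of order $p$ \cite[Theorem 14.6]{BGHS}.
\item For $n=p-1$ and $p\geq5$, Bobkova, Lachmann, Li, Lima, Stojanoska, and Zhang \cite[Theorem B]{B+} proved that the descent filtration of $\kappa_n$ has at most $n/2-1$ nonzero quotients. They are subquotients of the groups $H^{2nj+1}(\GG,\pi_{2nj}\E)$, for $1\leq j\leq n/2-1$.
\end{itemize}
The last paper also treats the normalizer $N$ of $C_p\subset\GG$. It shows that the exotic Picard group $\kappa_n^N$ of $\E^{hN}$ is a subquotient of $H^{2n+1}(N,\pi_{2n}\E)$.

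To pass from these bounds to a computation, one has to find the cohomology groups, the differentials, and the extensions. We do all three. The groups in question lie below the virtual cohomological dimension of $\GG$, so Farrell--Tate cohomology does not determine them. We prove in Theorem~\ref{thm:cohomology} that, for $n=p-1$,
\[H^*(\GG,\ZZ_p)\cong\Lambda(x_1,\dots,x_n)\otimes\ZZ_p[c]/(pc),\qquad |x_i|=2i-1,\quad |c|=2n.\]
For $1\leq j\leq n$ we show that $H^*(\GG,\pi_{2nj}\E)$ is generated over this ring by the Greek letter class $\alpha_j$, and we find its dimension in every degree.

A first application concerns the vanishing line of \cite[Theorem A]{B+}, whose sharpness for $p>3$ was left open there.

\begin{theoremA}[Theorem~\ref{thm:sharp}]
Let $p\geq5$ and $n=p-1$, and let $G$ be $N$ or $\GG$. The $E_{2n^2+2}$-page of the homotopy fixed point spectral sequence for $\E^{hG}$ is nonzero in filtration $2n^2+\mathrm{vcd}(G)$. Thus its vanishing line $s=2n^2+\mathrm{vcd}(G)+1$ cannot be lowered.
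\end{theoremA}

Our main result is the following. Here $\varphi$ is Euler's function.

\begin{theoremB}[Theorem~\ref{thm:kappa} and Corollary~\ref{cor:main}]
Let $p\geq5$ and $n=p-1$, and put
\[D_n=\frac1{2n}\sum_{d\mid n}\varphi(2d)\,2^{n/d}.\]
\begin{enumerate}
\item There are isomorphisms $\kappa_n^N\cong H^{2n+1}(N,\pi_{2n}\E)\cong(\ZZ/p)^{D_n}$.
\item There is an isomorphism $\kappa_n\cong(\ZZ/p)^{1+D_n/2}$. The descent filtration has exactly $n/2-1$ nonzero quotients, and they are the whole groups $H^{2nj+1}(\GG,\pi_{2nj}\E)$.
\item There is an isomorphism
\[\Pic_n\cong\ZZ_p^2\times\ZZ/(2p^n-2)\times(\ZZ/p)^{1+D_n/2}.\]
\end{enumerate}
\end{theoremB}

\begin{remark}
For $p=5,7,11,13$, the rank of $\kappa_{p-1}$ is $3,5,29,91$. At $p=3$ the formula gives $2$, in agreement with \cite{GHMR}.
\end{remark}

The proof has four steps. In Section~\ref{sec:classes} we construct the classes $x_i$ and $c$ from the algebraic $K$-theory of a $p$-adic field. This also controls the Adams operations on their lifts to topological $K$-theory, which is what will solve the extension problem. Clausen \cite{Cl} relates the same $K$-theory to $J$-homomorphisms.

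In Section~\ref{sec:vanishing} we reduce the cohomology of Lubin--Tate space to that of its closed point. We do so by writing cohomology on the stack of displays as the trace of a functor that contracts weights. The trace formula is a form of the one in \cite{BN}, and the argument is analogous to the use of the Lang map in \cite{BNP}.

Section~\ref{sec:cohomology} treats the closed point. It uses Ravenel's May spectral sequence, and a reduction to the flag variety in the manner of Dotto and Le Hung \cite{DL}. They study trivial coefficients at larger primes, where $\GG$ has no $p$-torsion; see also \cite{KS}.

In Section~\ref{sec:picard} we pass to Picard groups with a version of the truncated logarithm of Heard, Mathew, and Stojanoska \cite{HMS17}. The idea of producing exotic elements by a $J$-homomorphism comes from \cite{BBGHPS}.

\subsection*{Conventions}
From now on $p\geq5$, $n=p-1$, $q=2n$, and $k=\FF_{p^n}$. We write $\E_t=\pi_t\E$, and $\SS\subset\GG$ is the small stabilizer group. Profinite groups have continuous cohomology. The symbol $\doteq$ means equality up to a unit. Poincar\'e series are in the variable $z$ and are compared coefficientwise. We put
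\[f_r=\prod_{i=1}^r(1+z^{2i-1}).\]
For a subset $I$ of $\{1,\dots,n\}$, we write $x_I=\prod_{i\in I}x_i$.

\section{Preliminaries on the Morava stabilizer group}

\subsection{Subgroups and Farrell--Tate cohomology}
Recall that $\E_0=W(k)[\![u_1,\dots,u_{n-1}]\!]$. Let $I_h=(p,u_1,\dots,u_{h-1})$ and $\fm=I_n$. There are equivariant exact sequences
\begin{equation}\label{eq:vh}
0\to\E_{t-2(p^h-1)}/I_h\xrightarrow{\,v_h\,}\E_t/I_h\to\E_t/I_{h+1}\to0.
\end{equation}
By Galois descent, $H^*(\SS,M)=W(k)\otimes H^*(\GG,M)$ for a Morava module $M$.

Let $G$ be $\GG$ or $N$. Its central subgroup $\ZZ_p^\times$ acts on $\E_{2e}$ with weight $\pm e$. Hence $H^*(G,\E_t)=0$ unless $q\mid t$, and $H^*(G,\E_{jq})$ is killed by $p$ for $1\leq j\leq n$. The class $\alpha_j\in H^1(G,\E_{jq})$ is the Bockstein of $v_1^j$. It reduces to $jv_1^{j-1}\alpha_1$ modulo $p$.

We have $\SS=\cO_\DD^\times$ for a division algebra $\DD$ containing $L=\QQ_p(\zeta_p)$. The group
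\[C=1+\fm_L=C_p\times(1+\fm_L^2)\cong C_p\times\ZZ_p^n\]
is the normal Sylow subgroup of $N$. For any basis $a_1,\dots,a_n$ of $H^1(C,\ZZ_p)$, we have
\[H^*(C,\ZZ_p)=\Lambda(a_1,\dots,a_n)\otimes\ZZ_p[b]/(pb).\]
Here $b$ is the Bockstein of the projection $a\colon C\to C_p\cong\FF_p$. Restriction to $C$ and reduction modulo $\fm$ give a multiplicative map on Farrell--Tate cohomology
\[\red\colon\tH^*(G,\E_*)\to\tH^*(C,k)=\Lambda(a,a_1,\dots,a_n)\otimes k[b^{\pm1}].\]
Modulo $\fm$ and up to sign, $\alpha_1$ and $\beta_1$ are represented by $t_1$ and $\sum_{0<i<p}\frac1p\binom pi t_1^i\otimes t_1^{p-i}$; see \cite[\S6.4]{Rav}. Since $t_1|_C\doteq a$, we get
\begin{equation}\label{eq:red}
\red(\alpha_1)\doteq a,\qquad\red(\beta_1)\doteq b.
\end{equation}
Farrell--Tate cohomology agrees with ordinary cohomology above $\mathrm{vcd}(G)$, which is $n^2$ for $\GG$ and $n$ for $N$.

\begin{theorem}[{Symonds \cite{Sy}; see \cite[Theorem 3.3]{B+}}]\label{thm:symonds}
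For $G=\GG$ or $N$, the ring $\tH^*(G,\E_*)$ is an exterior algebra over $\FF_p[\beta_1^{\pm1},\Delta^{\pm1}]$, where $|\beta_1|=(2,pq)$ and $|\Delta|=(0,npq)$. The generators are $\alpha_1$ and classes of bidegree $(1,ip^2q)$ for $0\leq i<n$.
\end{theorem}

In particular, $\tH^*(G,\E_t)=0$ unless $t\equiv0$ or $q$ modulo $pq$. For each such $t$, it has total dimension $2^n$ in any $q$ consecutive degrees.

\begin{theorem}[{\cite[Corollary 4.8, Theorem 5.2 and its proof, Corollary 7.2]{B+}}]\label{thm:source}
Let $G=\GG$ or $N$, and let $d=\mathrm{vcd}(G)$.
\begin{enumerate}
\item Inverting $\beta_1$ in the homotopy fixed point spectral sequence $E_r$ for $\E^{hG}$ gives a spectral sequence with $\widehat E_2=\tH^*(G,\E_*)$ and $\widehat E_{nq+2}=0$. The map $E_r^{s,t}\to\widehat E_r^{s,t}$ is onto for $s\geq d$ and bijective for $s\geq d+r-1$.
\item The descent filtration of $\kappa_n^N$ is concentrated in degree $q+1$, and that of $\kappa_n$ vanishes above degree $n^2$.
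\end{enumerate}
\end{theorem}

\subsection{Comparison with the sphere}
For a spectrum $Z$ and a profinite set $P=\lim P_i$, let $\Map^c(P,Z)$ be the $p$-completion of $\operatorname{colim}Z^{P_i}$. For a compact $p$-adic Lie group $G$, put
\[Z^*(BG)=\pi_{-*}\Tot\Map^c(G^\bullet,Z).\]
If the groups $\pi_tZ$ are finitely generated $\ZZ_p$-modules, this has an Atiyah--Hirzebruch spectral sequence starting from $H^*(G,\pi_*Z)$.

For $G=\GG$ or $N$, let $\mathcal E^\bullet$ be the $K(n)$-local Amitsur complex of $\E^{hG}\to\E$. Its homotopy groups are the continuous cochains of $G$ with values in $\E_*$ \cite{DH}. The ring $\Map^c(P,S^0)$ is the completion of an ind-\'etale $S^0$-algebra, so $\mathcal E_\infty$-maps from it to a $p$-complete ring are the same as ring maps on $\pi_0$. This gives a map of cosimplicial $\mathcal E_\infty$-rings
\begin{equation}\label{eq:unit}
\Map^c(G^\bullet,S^0)\to\mathcal E^\bullet.
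\end{equation}
Recall that the only $p$-primary stable stems in degrees $1,\dots,nq$ are the groups $\ZZ/p$ in degree $jq-1$, detected by $\alpha_j$.

\begin{lemma}\label{lem:unit}
Let $x\in H^*(G,\ZZ_p)$, with reduction $\bar x$ modulo $p$.
\begin{enumerate}
\item For $1\leq j\leq n$, the map $H^*(G,\FF_p)\to H^{*+1}(G,\E_{jq})$ obtained by applying $\tau_{[jq-1,jq]}$ to \eqref{eq:unit} sends $\bar x$ to a unit multiple of $\alpha_jx$.
\item If $P^1\bar x$ is the reduction of an integral class $x'$, then $d_{q+1}(x)\doteq\alpha_1x'$ in the homotopy fixed point spectral sequence.
\end{enumerate}
\end{lemma}
\begin{proof}
The truncated map is linear over $\tau_{\leq1}\Map^c(G^\bullet,S^0)=\Map^c(G^\bullet,H\ZZ_p)$, and it sends $1$ to $\alpha_j$. This proves (1). Part (2) follows because the first $k$-invariant of the sphere is $P^1$.
\end{proof}

\section{Characteristic classes from algebraic \texorpdfstring{$K$}{K}-theory}\label{sec:classes}

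Let $\ell$ be the $p$-complete connective Adams summand, so that $\pi_*\ell=\ZZ_p[v]$ with $|v|=q$. Let $\psi$ be the Adams operation $\psi^{1+p}$. Rationalizing each Postnikov section of $\ell$ gives the Chern character
\[\ch\colon\ell^*(BG)\to H^*(G,\QQ_p)[v].\]
It is a ring map and commutes with $\psi$.

\begin{proposition}\label{prop:classes}
There are classes $\xi_i\in\ell^{2i-1}(B\GG)$, for $1\leq i\leq n$, and $\gamma\in\ell^q(B\GG)$ with the following properties. Let $x_i$ and $c$ be their images in $H^*(\GG,\ZZ_p)$.
\begin{enumerate}
\item We have $c|_C=b^n$ and $x_i|_C=b^{i-1}a_i$, for a basis $a_1,\dots,a_n$ of $H^1(C,\ZZ_p)$.
\item We have $(1+p)^n\psi(\gamma)=\gamma$ and $\ch(\xi_i)=x_i$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $F$ be $L$ or $\CC_p$. The germs of continuous $F$-valued functions at a point of a profinite set $P$ form a henselian local ring with residue field $F$. By Gabber's rigidity theorem \cite{Ga}, applied to stalks, the $p$-completed $K$-theory of the ring of continuous functions $P\to F$ is $\Map^c(P,K(F))$. A continuous representation of $G$ over $F$ therefore has a class in $K(F)^0(BG)$, which is additive and natural in $G$.

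By Suslin's theorem \cite{Su}, $K(\CC_p)^\wedge_p\simeq ku_p$. Self-maps of $KU_p$ are detected on homotopy groups, so a Galois automorphism acts as the Adams operation given by its cyclotomic character. Fix an automorphism $g$ of $\overline L$ over $L(\mu_{p^\infty})$. It acts trivially up to homotopy, and we obtain a map
\[K(L)\to KU_p^{h\langle g\rangle}\simeq KU_p\vee\Sigma^{-1}KU_p,\]
where $\langle g\rangle$ stands for $\ZZ$ acting through $g$. As $K(L)$ is connective, this map lifts to $ku_p\vee\Sigma ku_p$. A representation $V$ over $L$ thus has classes
\[[V]\in ku_p^0(BG),\qquad\xi(V)\in ku_p^1(BG)=\bigoplus_{i=1}^n\ell^{2i-1}(BG).\]

Take $G=\SS$, and take for $V$ the algebra $\DD$ as a right $L$-vector space of dimension $n$. Let $\xi_i$ be the components of $\xi(V)$. Let $\gamma$ be the last component of $[V]-n$ under $\tau_{\geq2}ku_p=\bigvee_{i=1}^n\Sigma^{2i}\ell$. These classes are invariant under conjugation by $\DD^\times$. They extend uniquely to $\GG$, since $[\GG:\SS]$ is prime to $p$.

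(1) Let $\vartheta\colon C\to\ZZ_p(1)\cong\ZZ_p$ be the Kummer character $u\mapsto(g(u^{1/p^r})/u^{1/p^r})_r$. An element of $C$ that becomes a $p$th power in $L(\mu_{p^\infty})$ lies in $C_p\cdot C^p$. So, by Kummer theory, every element of $H^1(C,\ZZ_p)/p$ arises from some $g$. Since $L$ is tamely ramified, $C/C_p\cong\fm_L^2$ is the regular representation of $\mathrm{Gal}(L/\QQ_p)=\FF_p^\times$. We may therefore choose $g$ so that the characters $\vartheta\circ s$, for $s\in\FF_p^\times$, form a basis of $H^1(C,\ZZ_p)$.

Suslin's equivalence identifies the map $(B\CC_p^\times)^\wedge_p=K(\ZZ_p(1),2)\to\Omega^\infty K(\CC_p)_p^\wedge$ with the tautological line bundle. This identification is compatible with the action of $g$, because $KU_p^{-1}(\CC P^\infty)=0$. Hence, for a character $\chi\colon C\to L^\times$, the pair $([\chi],\xi(\chi))$ is the class on $BC\times S^1$ of the line bundle whose first Chern class is the Kummer class of $\chi$ in $H^2(C\times\ZZ,\ZZ_p(1))$.

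Now $V|_C$ is the sum of the characters $s\colon C\to L^\times$. The Kummer class of $s$ has components $sb$ and $\vartheta\circ s$. Expanding the exponential, we find
\[c|_C=\sum_s\frac{(sb)^n}{n!}=b^n,\qquad x_i|_C=b^{i-1}\sum_s\frac{s^{i-1}}{(i-1)!}\,\vartheta\circ s,\]
where $s$ is lifted to a root of unity in $\ZZ_p$. The sums on the right form a basis, by the Vandermonde determinant.

(2) The representation $V\otimes_L\CC_p$ comes from the unique simple module over $\DD\otimes_{\QQ_p}\CC_p$, so it is isomorphic to its Galois conjugates. Thus $\psi$ fixes $[V]$, which is the first formula.

Next consider the Chern character of $\xi$ on the tautological representations of the groups $GL_r(\cO_L)$. Its homogeneous components are additive under block sum. By Lazard's comparison theorem \cite{Laz}, they are primitive classes in the stable cohomology of the $\QQ_p$-Lie algebras $\mathfrak{gl}_r(L)$. Such classes vanish on $\mathfrak{gl}_n(L)$ in degrees above $2n-1$. The coefficient of $v^j$ in $\ch(\xi_i)$ has degree $2i-1+jq$, so it vanishes for $j>0$.
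\end{proof}

\begin{corollary}\label{cor:tate}
For $G=\GG$ or $N$, we have
\[\tH^*(G,\E_*)=\Lambda(\alpha_1,x_1,\dots,x_n)\otimes\FF_p[c^{\pm1},\beta_1^{\pm1}].\]
\end{corollary}
\begin{proof}
The class $c$ is homogeneous and not nilpotent, so it is a unit by Theorem~\ref{thm:symonds}. By \eqref{eq:red} and Proposition~\ref{prop:classes}, the monomials of a given bidegree have independent images under $\red$. Now count dimensions.
\end{proof}

\section{A vanishing theorem on Lubin--Tate space}\label{sec:vanishing}

The goal of this section is the following result.

\begin{theorem}\label{thm:vanishing}
Let $1\leq h<n$ and $m=n-h$. Then $H^*(\SS,\E_{2e}/I_h)=0$ in each of the following cases:
\begin{enumerate}
\item[(a)] $e=1+p-p^i-p^h$ with $1\leq i\leq h$;
\item[(b)] $h\geq2$ and $e=m+p+p^2+\dots+p^h$;
\item[(c)] $h=2$ and $e=jn$ with $3\leq j\leq n$.
\end{enumerate}
\end{theorem}

All group schemes and stacks are over $k$. We write $W$ for the Witt vectors, with Frobenius $\sF$ and Verschiebung $\sV$. Weights are taken with respect to the diagonal torus $T\subset GL_n$, embedded by Teichm\"uller representatives. Its character group $X$ has basis $\ep_1,\dots,\ep_n$, with indices read modulo $n$. We put $|\lambda|=\sum\lambda_i$.

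\subsection{Traces}
Let $\Phi$ be an exact endofunctor of a small $k$-linear stable $\infty$-category $\cC$. Write $\Tr\Phi$ for the Hochschild complex of $\cC$ with coefficients in the bimodule $\Hom(-,\Phi-)$.

\begin{lemma}\label{lem:contract}
Let $\cC_0\subset\cC$ be a thick subcategory preserved by $\Phi$. If every object of $\cC$ is carried into $\cC_0$ by some power of $\Phi$, then $\Tr(\Phi|\cC_0)\to\Tr\Phi$ is an equivalence.
\end{lemma}
\begin{proof}
Let $\cC_r=\Phi^{-r}\cC_0$. The functors $\Phi|\cC_r$ and $\Phi|\cC_{r+1}$ are the two composites of the inclusion $\cC_r\to\cC_{r+1}$ with $\Phi\colon\cC_{r+1}\to\cC_r$. By cyclic invariance, the inclusion induces an equivalence on traces. Finally, traces commute with increasing unions.
\end{proof}

For an affine group scheme $\bP$, let $D^b(\bP)$ be the derived category of representations with finite-dimensional total cohomology. All simple representations that occur below are absolutely simple.

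\begin{lemma}\label{lem:trace}
Let $\bH\subset\bP$ be a subgroup, $\sigma\colon\bH\to\bP$ a homomorphism, and $\nu$ a finite-dimensional representation of $\bH$. Let $\bH$ act on $\bP$ by $g\cdot y=\sigma(g)yg^{-1}$. Suppose that $\Phi(Y)=R\sigma_*(\nu\otimes Y|_\bH)$ preserves $D^b(\bP)$, and that each object is killed by a power of $\Phi$. Then $R\Gamma([\bP/\bH],\nu)=0$.
\end{lemma}
\begin{proof}
External products generate $D^b(\bP\times\bP)$. By the K\"unneth formula, its ind-completion is the category of bimodules over $D^b(\bP)$. The ind-object $\cO(\bP)$ is the diagonal bimodule, because
\[R\Gamma(\bP\times\bP,\cO(\bP)\otimes(Y^*\boxtimes Y'))=R\Hom_\bP(Y,Y').\]
In other words, $\cO(\bP)$ is the coend of $Y\boxtimes Y^*$. Apply the functor $R\Gamma(\bH,\nu\otimes-)$, which commutes with increasing unions of representations. We find that $R\Gamma([\bP/\bH],\nu)$ is the coend of $R\Hom_\bH(\sigma^*Y,\nu\otimes Y)$, which is $\Tr\Phi$. Now use Lemma~\ref{lem:contract} with $\cC_0=0$.
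\end{proof}

We will compute $R\sigma_*$ with the next lemma. Note that $W[\sF]=\ker\sF$ is a module over $W/\sV W=\GG_a$.

\begin{lemma}\label{lem:pd}
Let $\mathfrak a$ be a finite-dimensional associative algebra, not necessarily unital. The cohomology of the group scheme $1+\mathfrak a\otimes W[\sF]$ with coefficients in $Y$ is computed by the Chevalley--Eilenberg complex $\Lambda^*\mathfrak a^*\otimes Y$.
\end{lemma}
\begin{proof}
The group $W[\sF]$ is the divided power hull of $0$ in $\GG_a$ \cite[\S3.4]{BL}. So our group is the divided power hull of the identity in the smooth group $(1+\mathfrak a)^\times$. By the Poincar\'e lemma, its divided power de Rham complex is an injective resolution of the trivial representation. Tensor with $Y$ and take invariants.
\end{proof}

\subsection{The stack of displays}
For $1\leq h\leq n$, let $\bP_h\subset GL_n(W)$ be defined by $g_{ij}\in\sV W$ for $i<\min(j,h)$. Let $\bH_h\subset\bP_h$ be defined by the further conditions $g_{in}\in\sV W$ for $i<n$. We call the remaining entries of $\bH_h$ \emph{free}. Let $\Pi e_i=e_{i+1}$ for $i<n$, and $\Pi e_n=pe_1$. Define
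\[\sigma\colon\bH_h\to\bP_h,\qquad\sigma(g)=\Pi\,\sF(g)\,\Pi^{-1},\]
where $p^{-1}\sF$ means $\sV^{-1}$ on $\sV W$. Then $\sigma^*\ep_{l+1}=p\ep_l$, and for $h<n$ the image of $\sigma$ is $\bP_{h+1}$. Put $\cX_h=[\bP_h/\bH_h]$, for the action in Lemma~\ref{lem:trace}.

The stack $\cX_1$ classifies the duals of Zink's displays \cite{Zi} of height $n$ and dimension one, not necessarily nilpotent. The point $y$ has Frobenius $y^{-1}\Pi\sF$. The standard representation gives the Dieudonn\'e bundle, whose determinant we call $\det$. The character $\ep_n$ gives its Hodge line $\omega$.

\begin{proposition}\label{prop:strata}
Let $1\leq h<n$ and $m=n-h$.
\begin{enumerate}
\item On $\cX_h$ we have $\ep_i\cong\omega^{p^i}$ for $0\leq i<h$. The map $\cX_{h+1}\to\cX_h$ is the inclusion of a Cartier divisor, cut out by a section of $\omega^{p^h-1}$.
\item The complement $\cU_h$ is the classifying stack of the automorphism group scheme of the sum of a connected display of height $h$ and an \'etale display of rank $m$.
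\item The completion of $\cX_h$ along $\cX_n$ is $[\operatorname{Spf}(\E_0/I_h)/\SS]$, and there $\omega$ corresponds to $\E_2/I_h$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Modulo $\sV$, the entry $y_{ii}$ for $1\leq i<h$ is an invertible section of $p\ep_{i-1}-\ep_i$, and $y_{hn}$ is a section of $p\ep_{h-1}-\ep_n$. The map $y\mapsto[y_{hh}:\dots:y_{h,n-1}]$ sends the divisor $y_{hn}=0$ equivariantly onto $\mathbb P^{m-1}=\bH_h/\bH_{h+1}$, with fiber $\bP_{h+1}$. So the quotient of this divisor is $\cX_{h+1}$.

(2) Consider a geometric point $y$. Modulo $p$, its Frobenius preserves $\langle e_h,\dots,e_n\rangle$ and is nilpotent on the quotient. On this subspace it has kernel $\langle e_n\rangle$ and image $y^{-1}\langle e_{h+1},\dots,e_n\rangle$. The \'etale rank is therefore $m$ exactly when $y_{hn}\neq0$ modulo $p$. By the classification of one-dimensional $p$-divisible groups, $\bH_h$ is transitive on the geometric points of this open set. The standard sum in (2) is such a point, given by a permutation matrix. Modulo each $\sV^r$, its orbit map is a surjection onto a smooth homogeneous variety, so it is faithfully flat. The same then holds in the limit.

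(3) By the theorem of Zink and Lau \cite{Zi,Lau}, the completion of $\cX_1$ classifies formal $p$-divisible groups of height $n$ and dimension one. By Lubin--Tate theory it is $[\operatorname{Spf}(\E_0/p)/\SS]$. The argument for (2) gives $\cX_n=B\SS$, so the $n-1$ sections in (1) give a regular system of parameters of $\E_0/p$. The ideal of $\cX_h$ is thus prime. It cuts out the points of height at least $h$, so it is $I_h$.
\end{proof}

\begin{lemma}\label{lem:open}
For $1\leq h<n$ and every integer $r$, we have $R\Gamma(\cU_h,\omega^r\otimes\det^{-1})=0$.
\end{lemma}
\begin{proof}
We first describe the automorphism group. A map from an \'etale display of rank one to the connected one has coordinates satisfying $x=p\sF^hx$, so it is zero. A map in the other direction is an element of
\[\mathcal N=\ker(\sV-\sF^{h-1}\colon W\to W).\]
The automorphism group therefore has a normal subgroup $GL_m(\ZZ_p)\ltimes\mathcal N^m$. It acts trivially on $\omega$, and on $\det$ through the determinant. It suffices to prove the vanishing for this subgroup.

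If $h=1$, then $\mathcal N=0$. Otherwise $\sV$ is injective on $\mathcal N$, with cokernel $\ker(\sF^{h-1}|\GG_a)$ by the snake lemma. The Cartier dual of $\mathcal N$ is then a smooth formal group of dimension $h-1$. In both cases,
\[H^*(\mathcal N^m,k)=\Lambda^*\big((k^m)^*\otimes k^{h-1}\big).\]
We are reduced to proving $H^*(GL_m(\ZZ_p),\nu)=0$ for an algebraic representation $\nu$ of $GL_m$ whose weights have all coordinates in $[-h,-1]$.

By Lang's theorem, $BGL_m(\ZZ_p)$ is the stack of Lemma~\ref{lem:trace} for $\bP=\bH=GL_m(W)$ and $\sigma=\sF$. Let $\lambda'$ be a weight of $\Phi Y$. By Lemma~\ref{lem:pd}, $p\lambda'$ is the sum of a weight $\lambda$ of $Y$, a weight of $\nu$, and distinct roots. Since $h+m-1=p-2$, we get
\[p\lambda'_l\geq\lambda_l-(p-2),\qquad p|\lambda'|<|\lambda|.\]
By the first inequality, all coordinates become and remain nonnegative under iteration. By the second, their sum then decreases strictly. So a power of $\Phi$ kills $Y$.
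\end{proof}

\subsection{Contraction of weights}
In each case of Theorem~\ref{thm:vanishing}, write $e=\sum_{i=0}^hd_ip^i$ as follows. In (a), take the signed digits displayed there. In (b), take $(d_0,\dots,d_h)=(m,1,\dots,1)$. In (c), take $(p-j,j-1,0)$. In every case
\begin{equation}\label{eq:d0}
1\leq d_0\leq m.
\end{equation}
Let $\Omega=m\ep_n-\ep_h-\dots-\ep_{n-1}$, a character of $\bH_h$. By Proposition~\ref{prop:strata}(1), its line bundle on $\cX_h$ is
\begin{equation}\label{eq:canonical}
\Omega\cong\omega^{\,n+\sum_{i<h}(p^i-1)}\otimes{\det}^{-1}.
\end{equation}

\begin{proposition}\label{prop:global}
In each case of Theorem~\ref{thm:vanishing}, we have $R\Gamma(\cX_h,\Omega\otimes\omega^{-e})=0$.
\end{proposition}
\begin{proof}
\emph{Step 1: factoring $\sigma$.} Let $\mathfrak A\subset M_n(\ZZ_p)$ be the order of matrices whose $(i,j)$ entry is divisible by $p$ when $i\leq h$ and $i<j$. Let $\widetilde\bP=(\mathfrak A\otimes W)^\times$. Then $\sigma$ factors as
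\[\bH_h\xrightarrow{\ \phi\ }\widetilde\bP\xrightarrow{\ \pi\ }\bP_h.\]
In the evident basis of $\mathfrak A$, the map $\phi$ permutes the entries, applying $\sF$ to the free ones and $\sV^{-1}$ to the others. It is faithfully flat, and its kernel is $1+\mathfrak a\otimes W[\sF]$, where $\mathfrak a$ is spanned by the free entries. Since $p=\sV\sF$, the map $\pi$ is faithfully flat onto $\bP_{h+1}$. Its kernel has the same form, with one entry for each $(i,j)$ such that $i\leq h$ and $i<j$. Finally, $\bP_h/\bP_{h+1}=\mathbb P^m$. By Lemma~\ref{lem:pd}, both $R\phi_*$ and $R\pi_*$ preserve $D^b$.

Put $\nu'=\Omega-\sum_{i<h}d_i\ep_i$. Our line bundle corresponds to the character $\nu=\nu'-d_h\phi^*\ep_h$. Consider the endofunctor
\[\Psi(Y)=R\phi_*\big(\nu'\otimes R\pi_*(Y\otimes\ep_h^{-d_h})\big)\]
of $D^b(\widetilde\bP)$. By the projection formula, $\Psi$ and the functor $\Phi$ of Lemma~\ref{lem:trace} are composites of the same two functors in opposite orders. So it suffices to show that each object is killed by a power of $\Psi$.

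\emph{Step 2: bounding weights.} Let $-\lambda'$ be a weight of $\Psi Y$. We claim that $Y$ has a weight $-\lambda$ such that
\begin{gather}
|p\lambda'_{l+1}-\lambda_l-d_l|\leq p-2\qquad(1\leq l<h),\label{eq:w1}\\
\lambda_--(p-2)\leq p\lambda'_{l+1}\leq\lambda_++(p-2)\qquad(h\leq l\leq n),\label{eq:w2}\\
p|\lambda'|=|\lambda|+\textstyle\sum_id_i.\label{eq:w3}
\end{gather}
Here $\lambda_-$ and $\lambda_+$ are the least and the greatest of $\lambda_h+d_h,\lambda_{h+1},\dots,\lambda_n$.

The weights of the cohomology of $\ker\pi$ have the form $\eta+\delta$, where $\eta=-\lambda-d_h\ep_h+\delta'$. Here $\delta'$ is a sum of distinct roots $\ep_j-\ep_i$ with $i<\min(j,h)$, and $\delta$ is a sum of distinct roots $\ep_j-\ep_h$ with $j>h$. By Kempf vanishing, we may compute the induction of a simple module from $\bP_{h+1}$ to $\bP_h$ by inducing from the lower triangular Borel subgroup of the block $GL_{m+1}$. By the strong linkage principle \cite[II.6.13]{Ja}, the weight $\eta+\delta$ contributes simple modules of highest weight at most
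\[w(\eta+\delta+\rho)-\rho\leq w\eta\]
for some $w\in\Sigma_{m+1}$. The inequality holds because $\rho+\delta$ has the form $\frac12\sum_{\alpha>0}\pm\alpha$. All weights so obtained therefore lie in the convex hull of $\Sigma_{m+1}\eta$.

We get $-\sigma^*\lambda'$ from such a weight by adding $\nu'$ and distinct roots $\ep_j-\ep_i$ with $(i,j)$ free. These roots and $\delta'$ together change the $l$th coordinate by an amount in
\[[1-n,n-1]\ \text{ if }l<h,\qquad[2-n,n-1]\ \text{ if }h\leq l<n,\qquad[1-n,h-1]\ \text{ if }l=n.\]
In the three cases, $\nu'_l$ is $-d_l$, $-1$, and $m-d_0$. The claim now follows from \eqref{eq:d0} and $n-1=p-2$.

\emph{Step 3: a vanishing criterion.} We claim that $\Psi Y=0$ if all its weights lie in the span of $\ep_2,\dots,\ep_h$. Otherwise its lowest cohomology group contains a character $\chi$ in this span, and
\[0\neq R\Hom(\chi,\Psi Y)=R\Gamma\big(\bH_h,\phi^*\chi^{-1}\otimes\nu'\otimes R\pi_*(Y\otimes\ep_h^{-d_h})\big).\]
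The coefficients are the product of $\ep_n^{m+1-d_0}$ and an object restricted from $\bP_h$. On $\bP_h/\bH_h=\mathbb P^m$, this character gives $\cO(d_0-m-1)$, which is acyclic by \eqref{eq:d0}. So the right-hand side is zero, a contradiction.

\emph{Step 4: iteration.} Each weight of $\Psi^rY$ is the end of a chain of $r$ steps satisfying \eqref{eq:w1}--\eqref{eq:w3}, starting from one of finitely many weights.

In case (a) we have $\sum d_i=0$, $d_1\leq1$, $d_h<0$, and $d_l\leq0$ for $l\geq2$. The largest coordinate decreases strictly as long as it exceeds $1$. Once it is at most $1$, all coordinates except possibly the second are nonpositive after one step. After another step all are nonpositive, and they remain so. By \eqref{eq:w3}, eventually $|\lambda|=0$. Thus $0$ is the only possible weight of $\Psi^rY$ for large $r$, and Step 3 applies.

In cases (b) and (c) we have $d_i\geq0$ and $\sum d_i=p-1$. The least coordinate increases strictly as long as it is negative, and \eqref{eq:w3} forces $|\lambda|=1$ eventually. So $\lambda$ enters the set $\{\ep_1,\dots,\ep_n\}$ and stays there. We may assume that $Y$ is simple, with weights among the $-\ep_i$. If $\lambda_+\leq1$ for all its weights, then $\lambda'\in\{\ep_2,\dots,\ep_h\}$ by \eqref{eq:w2}, and $\Psi Y=0$ by Step 3. The only other possibility is $Y=\ep_h^{-1}$ in case (b). Then \eqref{eq:w1} for $l=h-1$ shows that $\ep_h^{-1}$ is not a composition factor of $\Psi Y$. Hence $\Psi^2Y=0$.
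\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vanishing}]
Let $\mathcal L=\Omega\otimes\omega^{-e}$ on $\cX_h$, and let $h\leq i<n$. By Proposition~\ref{prop:strata}(1), the local cohomology sheaf of $\mathcal L$ along $\cU_i$ has an exhaustive filtration whose quotients are line bundles $\mathcal L\otimes\omega^r$ on $\cU_i$. These are acyclic by \eqref{eq:canonical} and Lemma~\ref{lem:open}. So the cohomology of $\mathcal L$ with support in $\cX_n$ equals $R\Gamma(\cX_h,\mathcal L)$, which is zero. By Proposition~\ref{prop:strata}(3), this says that
\[H^*(\SS,H^m_\fm(\mathcal L))=0.\]

The Kodaira--Spencer isomorphism identifies the canonical module of $\E_0/p$ with $\omega^n\otimes\det^{-1}$ \cite{HG}. By adjunction and \eqref{eq:canonical}, the canonical module of $\E_0/I_h$ is $\Omega$. The residue pairing therefore makes $H^m_\fm(\mathcal L)$ the continuous dual of $M=\E_{2e}/I_h$. We conclude that $H_*(\SS,M)=0$.

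The open normal subgroup $U=1+p\cO_\DD$ satisfies Poincar\'e duality \cite{Laz}, and $\SS$ acts trivially on its orientation. Hence $R\Gamma(U,M)$ is a bounded complex of $\SS/U$-modules whose hyperhomology is a shift of $H_*(\SS,M)=0$. Its Tate cohomology is then $H^*(\SS,M)$, which vanishes in negative degrees. By \cite{BCR}, Tate cohomology of a finite group that vanishes in enough consecutive degrees vanishes in all degrees. So $H^*(\SS,M)=0$.
\end{proof}

\section{Cohomology with coefficients in \texorpdfstring{$\E_{jq}$}{E\_jq}}\label{sec:cohomology}

We identify $\SS$ with the group of $\sigma$-fixed points in $\bH_n(k)$. It acts on $V=k^n$ through the lower triangular Borel subgroup $B\subset GL_n$. Theorem~\ref{thm:vanishing} will reduce our computation to the three $B$-modules
\[M_0=k,\qquad M_1=V^*\otimes\ep_1,\qquad M_2=\det V.\]

\subsection{Lie algebra cohomology}
The algebra $k\otimes\gr\cO_\DD$ has a basis of periodic matrix units $e_{ij}$, for $i\geq j$. Here $e_{i+n,j+n}=e_{ij}$, and $e_{i+n,j}$ is the class of $pe_{ij}$. The element $e_{ij}$ has weight $\ep_i-\ep_j$, and we call $i-j$ its \emph{level}. Let $\fn$ be the Lie algebra spanned by levels $1,\dots,n$, with the higher levels set to zero. Define $\fn'$ in the same way, using levels $1,\dots,n+1$. Then
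\[\fn=\fu\ltimes(\mathfrak{gl}_n/\fu),\]
where $\fu$ is the nilradical of $\mathfrak b=\operatorname{Lie}B$ and the second factor is abelian. It acts on the modules $M_i$ through $\fu$. A subscript on cohomology denotes a weight space.

\begin{lemma}\label{lem:lie}
The Poincar\'e series of
\[H^*(\fn,M_0)_0,\qquad H^*(\fn,M_1)_0,\qquad H^*(\fn,M_2)_{n\ep_i}\]
are at most $f_n$, $(1+z)f_{n-1}$, and $z^{n-1}(1+z)f_{n-1}$, respectively.
\end{lemma}
\begin{proof}
Let $M=M_0$ or $M_1$, and put $Y=\Lambda^*\mathfrak b\otimes M$. Since $(\mathfrak{gl}_n/\fu)^*\cong\mathfrak b$, we have $H^*(\fn,M)=H^*(\fu,Y)$, in total degree. The weights of $\Lambda^*\fu^*\otimes Y$ have coordinates of absolute value less than $p$, so the only one divisible by $p$ is zero. The spectral sequence of \cite[I.9.20]{Ja} for the Frobenius kernel $B_1$ thus reads
\[\mathrm{Sym}^*(\fu^*)^{(1)}\otimes H^*(\fu,Y)_0\Rightarrow H^*(B_1,Y).\]
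A nonzero sum of weights of $\fu^*$ has no $B$-cohomology, and $H^*(B,k)=k$. It follows that $H^*(\fu,Y)_0\cong H^*(B,Y)$.

We bound the last group on the variety of flags $V_1\subset\dots\subset V_n=V$. There $\mathfrak b$ is filtered with quotients $\Hom(V_r/V_{r-1},V_r)$. Push forward in turn, for $r=1,\dots,n$, along the bundle of hyperplanes $V_{r-1}\subset V_r$. The direct image of $\Lambda^sV_r\otimes\cO(-s)$ is $\cO$ for $s=0$, is $\cO[1-r]$ for $s=r$, and is zero otherwise. So step $r$ contributes the factor $1+z^{2r-1}$, which gives the bound for $M_0$. For $M_1$, the last step is twisted by $V^*\otimes\cO(1)$. Only $s=0$ and $s=1$ contribute, and each gives $H^*(GL_n,V^*\otimes V)=k$.

For $M_2$, we need the cochains on $\fn$ of weight $\sum_l(\ep_i-\ep_l)$. Such a monomial contains the duals of all $n-1$ off-diagonal units in column $i$, and of none in row $i$. The complex is therefore the tensor product of three factors: a line in degree $n-1$, the exterior algebra on the dual of $e_{i+n,i}$, and the weight zero cochains on the units with both indices different from $i$. Those units span the analogue of $\fn$ for $GL_{n-1}$, to which the argument for $M_0$ applies.
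\end{proof}

\subsection{The May spectral sequence}
Ravenel's filtration of the Sylow subgroup of $\SS$ gives level $i+rn$ the degree $p^ri$, for $1\leq i\leq n$ \cite[\S6.3]{Rav}. Over $k$, the associated graded of the completed group ring is the restricted enveloping algebra $R$ of a Lie algebra with basis $e_{ij}$, for $i>j$. Brackets are matrix commutators up to level $n+1$ and vanish above it, and
\[e_{ij}^{[p]}=e_{i+1+n,\,j+1}.\]
(In level one the $p$th power map has an extra term, the matrix power, but it vanishes on matrix units.) Put $w_j=e_{j+1,j}^p$ and $w'_j=e_{j+1+n,j}$, for $j\in\ZZ/n$. These form a central regular sequence in $U=U(\fn')$. Comparing Poincar\'e--Birkhoff--Witt bases gives
\[R=U/(w_{j-1}-w'_j:j\in\ZZ/n).\]
The subgroup $k^\times\subset\SS$ lies in $T$ and has character group $X/(\sigma^*-1)X$. We obtain spectral sequences
\[E_1(M)=\Ext_R(k,M)^{k^\times}\Rightarrow H^*(\SS,M),\]
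which are modules over the one for $M_0$.

\begin{proposition}\label{prop:may}
There is a class $\bar c\in E_1(M_0)$ of degree $q$ with the following property. For $i=0,1,2$, the module $E_1(M_i)$ is the cohomology of a semifree dg module over $k[\bar c]$ whose generators have Poincar\'e series at most $g_i$, where
\[g_0=(1+z^{q-1})f_n,\qquad g_1=(1+z)f_n,\qquad g_2=z^n(1+z)^2f_{n-1}.\]
\end{proposition}
\begin{proof}
We use the cohomology operators of a regular sequence, as in \cite{AB}. Form the Koszul algebra $U\otimes\Lambda(\tau_j,\tau'_j)$, with $d\tau_j=w_j$ and $d\tau'_j=w'_j$. Let $F\to k$ be an $X$-graded semifree resolution over it, of finite type. Put
\[\mathcal M=\Hom_U(F,M)\otimes k[\chi_j,\chi'_j],\]
with differential $d+\sum_j(\chi_j\tau_j+\chi'_j\tau'_j)$. The variables $\chi_j,\chi'_j$ have degree $2$ and are dual to $w_j,w'_j$. For a subspace $\mathfrak f$ of the span of the $w_j$ and $w'_j$, the Koszul algebra on $\mathfrak f$ resolves $U/(\mathfrak f)$. Hence $\mathcal M/(\mathfrak f^\perp)$ computes $\Ext_{U/(\mathfrak f)}(k,M)$. In particular,
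\begin{equation}\label{eq:fibers}
H^*\big(\mathcal M/(\chi_j)_j\big)=H^*(\fn,M),\qquad H^*\big(\mathcal M/(\chi_{j-1}+\chi'_j)_j\big)=\Ext_R(k,M).
\end{equation}
The operators act on $\Ext_R(k,M)$ by multiplication with their values on $1\in\Ext_R(k,k)$. We take $\bar c=\prod_j\chi_j$.

Let $P=k[s_j:j\in\ZZ/n]$, where $s_j$ has degree $2$ and weight $\ep_j-\ep_{j+1}$. Let $\mathcal A$ be the dg category with object set $X$ and $\mathcal A(\mu,\lambda)=P_{\mu-\lambda}$. Define a bimodule by
\[\cB(\mu,\lambda)=\mathcal M_{\sigma^*\mu-\lambda}.\]
Here $s_j$ acts by $\chi'_j$ in the variable $\lambda$, and by $-\chi_{j-1}$ in the variable $\mu$. Compute the Hochschild complex of $\cB$ with the Koszul resolution of the diagonal of $P$. The result is the $k^\times$-invariant part of the Koszul complex of $\mathcal M$ on the elements $\chi_{j-1}+\chi'_j$. By \eqref{eq:fibers}, its cohomology is $E_1(M)$. The class $\bar c$ acts through the central element $\prod s_j$ of $\mathcal A$, in the variable $\mu$.

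The module $\cB(-,\lambda)$ is bounded below. By \eqref{eq:fibers}, its minimal semifree model has generators $H^*(\fn,M)_{\sigma^*\mu-\lambda}$ at the object $\mu$. There are finitely many in all, so $\cB$ defines an endofunctor $\Theta$ of the perfect $\mathcal A$-modules. If $\mu$ occurs in $\Theta\lambda$, then $M$ has a weight $\nu$ with
\[|p\mu_{l+1}-\lambda_l-\nu_l|\leq p-2\quad\text{for all }l,\qquad p|\mu|=|\lambda|+|\nu|.\]
We iterate as in Step 4 of Proposition~\ref{prop:global} and apply Lemma~\ref{lem:contract}.

For $M_0$ and $M_1$, we have $|\nu|=0$, $\nu_1\leq1$, and $\nu_l\leq0$ for $l\neq1$. As in case (a), we may replace $\mathcal A$ by the single object $0$, whose endomorphism ring is $k[\bar c]$. The Hochschild complex is then the cone of a $k[\bar c]$-linear map $\cB(0,0)[-q]\to\cB(0,0)$. Multiplying the bounds of Lemma~\ref{lem:lie} by $1+z^{q-1}$ gives $g_0$ and $g_1$.

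For $M_2$, as in case (b), we may restrict to the objects $\ep_1,\dots,\ep_n$. They span the path category of the cyclic quiver with arrows $s_i\colon\ep_i\to\ep_{i+1}$. The Hochschild complex is the cone of a map
\[\bigoplus_i\cB(\ep_{i+1},\ep_i)[-2]\to\bigoplus_i\cB(\ep_i,\ep_i)\]
that sends the $i$th summand into the summands $i$ and $i+1$. The inequalities show that $\Theta\ep_i$ is built from $\ep_{i+1}$ alone, with generators $H^*(\fn,M_2)_{n\ep_i}$. Precomposition with $s_i$ is an isomorphism $\mathcal A(\ep_{i+1},\ep_{i+1})[-2]\to\mathcal A(\ep_i,\ep_{i+1})$. So each diagonal component of our map is an equivalence. Cancelling $n-1$ of them leaves the cone of a $k[\bar c]$-linear self-map of $\cB(\ep_1,\ep_n)[-2]$. Multiplying the third bound of Lemma~\ref{lem:lie} by $z+z^2$ gives $g_2$.
\end{proof}

\subsection{The computation}
\begin{theorem}\label{thm:cohomology}
\leavevmode
\begin{enumerate}
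\item We have $H^*(\GG,\ZZ_p)=H^*(\SS,\ZZ_p)=\Lambda(x_1,\dots,x_n)\otimes\ZZ_p[c]/(pc)$. The mod $p$ cohomology is $\Lambda(x_1,\dots,x_n,y)\otimes\FF_p[c]$, where $c$ is the Bockstein of $y$, and it injects into $H^*(C,\FF_p)$.
\item The classes $\alpha_1x_Ic^r$, for $r\geq0$, form an $\FF_p$-basis of $H^*(\GG,\E_q)$.
\item For $2\leq j\leq n$, we have $H^*(\GG,\E_{jq})=\alpha_j\cdot H^*(\GG,\ZZ_p)$. This is an $\FF_p$-vector space with Poincar\'e series $zf_{n-1}$.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) Proposition~\ref{prop:classes}(2) gives $pc=0$, so $c$ is the integral Bockstein of a class $y$. Then $y|_C$ is $ab^{n-1}$ plus a polynomial in $b$ and the $a_i$. The monomials $x_Ic^r$ and $x_Iyc^r$ therefore have independent restrictions to $C$. Their Poincar\'e series is $g_0/(1-z^q)$. By Proposition~\ref{prop:may}, they form a basis of $H^*(\SS,\FF_p)$, and the May spectral sequence for $M_0$ collapses. The Bockstein homology is spanned by the integral classes $x_I$, which gives the integral statement.

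(2) Modulo $\fm^2$, the Dieudonn\'e crystal over $\E_0/p$ is equivariantly trivial. The Kodaira--Spencer isomorphism then identifies $V^*$ with $\omega^{-1}/\fm^2$. Also $\omega^p$ is constant modulo $\fm^2$, with fiber $\ep_1$. Thus $\E_q/(p,\fm^2)\cong M_1$.

The ideal $\fm^2$ of $\E_0/p$ has an invariant filtration with quotients $u_iu_h\cdot\E_0/I_h$, for $1\leq i\leq h<n$. After tensoring with $\E_q$, these are the modules in Theorem~\ref{thm:vanishing}(a). So $H^*(\SS,\E_q/p)\cong H^*(\SS,M_1)$, whose Poincar\'e series is at most $g_1/(1-z^q)$. Since $p$ kills $H^*(\GG,\E_q)$, the Poincar\'e series of that group is at most $zf_n/(1-z^q)$. The classes $\alpha_1x_Ic^r$ are independent by Corollary~\ref{cor:tate}, and they attain this bound.

(3) Put $e_h=n+\sum_{i<h}(p^i-1)$. Then $2e_2=2q$ and $\E_{2e_n}/\fm\cong M_2$. For $2\leq h<n$, the module $\E_{2e_{h+1}}/I_h$ is acyclic by Theorem~\ref{thm:vanishing}(b). The connecting maps of \eqref{eq:vh} thus give an $H^*(\SS,k)$-linear isomorphism
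\[H^*(\SS,M_2)\cong H^{*+n-2}(\SS,\E_{2q}/I_2).\]
We obtain a long exact sequence
\begin{equation}\label{eq:les}
\cdots\to H^{s-n+1}(\SS,M_2)\to H^s(\SS,\E_q/p)\xrightarrow{v_1}H^s(\SS,\E_{2q}/p)\to H^{s-n+2}(\SS,M_2)\to\cdots.
\end{equation}

By Theorem~\ref{thm:symonds}, $H^s(\SS,\E_{2q}/p)=0$ for large $s$. By (2), $H^*(\SS,M_2)$ then has dimension $g_1(1)=2^{n+1}$ in any $q$ consecutive large degrees. But $g_2(1)=2^{n+1}$ as well. So the dg module of Proposition~\ref{prop:may} attains the bound $g_2$, and its differential is zero, since a nonzero differential on a free $k[\bar c]$-module lowers the rank. The class $\bar c$ is a permanent cycle by (1), so the May differentials vanish for the same reason. Hence $H^*(\SS,M_2)$ has Poincar\'e series $g_2/(1-z^q)$, and a lift of $\bar c$ acts injectively on it.

It follows that the map from the bounded module $H^*(\SS,\E_{2q}/p)$ to $H^*(\SS,M_2)$ is zero. So $v_1$ is onto in \eqref{eq:les}, and $H^*(\SS,\E_{2q}/p)$ has Poincar\'e series
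\[\frac{g_1-z^{n-1}g_2}{1-z^q}=(1+z)f_{n-1}.\]
By Theorem~\ref{thm:vanishing}(c), multiplication by $v_1^{j-2}$ identifies this group with $H^*(\SS,\E_{jq}/p)$ for $j\leq n$. Together with (2), this shows that $H^*(\GG,\E_{jq}/p)$ is generated over $H^*(\GG,\ZZ_p)$ by $v_1^j$ and $v_1^{j-1}\alpha_1$. Since $p$ kills $H^*(\GG,\E_{jq})$, the Bockstein maps onto that group. It sends the two generators to $\alpha_j$ and $0$. Both assertions follow.
\end{proof}

\section{Sharpness of the vanishing line}

\begin{theorem}\label{thm:sharp}
Let $G=\GG$ or $N$, and let $d=\mathrm{vcd}(G)$. Then $E_{2n^2+2}^{2n^2+d,*}\neq0$ in the homotopy fixed point spectral sequence for $\E^{hG}$.
\end{theorem}
\begin{proof}
Restricting to $C$ and using Theorem~\ref{thm:cohomology}(1), we find $P^1x_i=(i-1)cx_i$ and $P^1c=-c^2$. The classes $c^p$ and $\beta_1$ are $d_{q+1}$-cycles. So Lemma~\ref{lem:unit}(2) gives, in $\widehat E_{q+1}$ and for all integers $r$ and $l$,
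\begin{equation}\label{eq:d}
d_{q+1}(x_Ic^r\beta_1^l)\doteq\Big(\sum_{i\in I}(i-1)-r\Big)\,\alpha_1x_Ic^{r+1}\beta_1^l.
\end{equation}
Choose $r\equiv2\pmod p$ with $1+pr\equiv0\pmod{p^n-1}$. Choose $l$ so that
\[w=\alpha_1x_1\cdots x_nc^r\beta_1^l\]
has filtration $d-1$, and let $t$ be its internal degree. For $x\in\tH^{d-1}(G,\E_t)$, let $\lambda(x)\in k$ be the coefficient in $\red(x)$ of the monomial divisible by $a\,a_1\cdots a_n$. Then $\lambda(w)\neq0$, and $\lambda$ vanishes on the other monomials of Corollary~\ref{cor:tate}. Since $\sum_{i=1}^n(i-1)\equiv1\pmod p$, formula \eqref{eq:d} shows that $\lambda$ vanishes on $d_{q+1}$-boundaries.

We claim that $\lambda$ also vanishes on the image of $H^{d-1}(G,\E_t)$. For $G=N$, this holds because the monomial in question is $a\,a_1\cdots a_nb^{-1}$. For $G=\GG$, we have $t=-nq(1+pr)$, so $\SS$ acts trivially on $\E_t/\fm$. The reduction of an ordinary class then comes from $H^{n^2-1}(\SS,k)$. In the basis of Theorem~\ref{thm:cohomology}(1), only multiples of $x_1\cdots x_ny$ involve $a\,a_1\cdots a_n$, and they have larger degree.

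Since $t\equiv q\pmod{pq}$, sparseness leaves only two possible differentials in this bidegree before $\widehat E_{nq+2}$. They are the incoming $d_{q+1}$ and the outgoing $d_{nq+1}$. Thus $w$ gives a class in $\widehat E_{nq+1}$ that is not in the image of $E_{nq+1}$. Moreover $d_{nq+1}$ is injective on this bidegree, because $\widehat E_{nq+2}=0$.

By Theorem~\ref{thm:source}(1), the class $d_{nq+1}(w)$ lifts to a cycle in $E_{nq+1}^{nq+d,*}$. If this lift were the boundary of some class, that class would map to $w$. So the lift is nonzero on $E_{nq+2}$.
\end{proof}

\begin{remark}
The corresponding statement for $\GG$ at $p=3$ is proved in \cite{GHMR}. We do not claim that the classes above survive to $E_\infty$.
\end{remark}

\section{Computing the Picard groups}\label{sec:picard}

\subsection{Descent and the truncated logarithm}
Let $G=\GG$ or $N$. The Picard spectrum of $K(n)$-local $\E^{hG}$-modules is $\tau_{\geq0}\Tot\mathfrak{pic}(\mathcal E^\bullet)$; see \cite{Mor} and \cite[\S6]{B+}. The group $\kappa_n^G$ is the part of $\pi_0$ in filtration at least two. It is thus the cokernel of the boundary map
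\[H^0(G,\E_0^\times)\to\pi_{-1}\Tot\tau_{\geq1}\mathrm{gl}_1\mathcal E^\bullet.\]

\begin{lemma}\label{lem:units}
We have $\kappa_n^G\cong\pi_{-1}\Tot\tau_{\geq q-1}\mathrm{gl}_1\mathcal E^\bullet$.
\end{lemma}
\begin{proof}
The period map \cite{HG} from the generic fiber of Lubin--Tate space to $\mathbb P^{n-1}$ is \'etale and equivariant. The group $C$ acts on $\mathbb P^{n-1}$ through the $n$ embeddings of $L$, so its Lie algebra spans the tangent space on a dense open set. A $C$-invariant function therefore has zero differential, and $\E_0^C=W(k)$. Since $N$ maps onto the Galois group, $H^0(G,\E_0^\times)=\ZZ_p^\times$. These units come from the $p$-complete sphere, so the boundary map is zero. By sparseness, we may replace $\tau_{\geq1}$ by $\tau_{\geq q-1}$.
\end{proof}

The complex $J$-homomorphism restricts to a map of spectra $\Sigma^{q-1}\ell\to\tau_{\geq1}\mathrm{gl}_1S^0_p$, which is onto on homotopy in degrees up to $nq$. Together with \eqref{eq:unit}, it gives a homomorphism
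\[J\colon\ell^q(BG)\to\kappa_n^G.\]

The next lemma is a form, at the level of spectra, of the comparison in \cite{HMS17}.

\begin{lemma}\label{lem:log}
For $d\geq1$ and a $p$-local $\mathcal E_\infty$-ring $A$, there is a natural equivalence
\[\tau_{[d,pd-1]}\mathrm{gl}_1A\simeq\tau_{[d,pd-1]}A\]
that induces the usual identification of homotopy groups.
\end{lemma}
\begin{proof}
Let $Z$ be a $d$-connective $p$-local spectrum. The Goodwillie tower of $\Sigma^\infty\Omega^\infty Z$ has layers $(Z^{\otimes s})_{h\Sigma_s}$, and the map to its $(p-1)$st stage has $pd$-connective fiber \cite{AK}. The Tate construction for $\Sigma_s$ vanishes $p$-locally when $s<p$. So this stage splits naturally as the sum of its layers, by the McCarthy--Kuhn pullback square \cite[Proposition 1.9]{Ku}. We obtain a natural map $Z\to\tau_{<pd}\Sigma^\infty\Omega^\infty Z$. On homotopy groups it is the stabilization map. Indeed, by naturality it suffices to check this on the bottom class of a sphere, where the higher layers do not contribute.

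Take $Z=\tau_{\geq d}\mathrm{gl}_1A$, and compose with the adjoint of the natural equivalence of spaces $\Omega^\infty Z\simeq\Omega^\infty\tau_{\geq d}A$.
\end{proof}

Now let $G=\GG$, and put $\cR=\Tot\tau_{[q-1,nq]}\mathcal E^\bullet$. This is a nonunital ring spectrum. It has a finite filtration whose quotients have homotopy groups $H^*(\GG,\E_{jq})$, for $1\leq j\leq n$. Since $nq<p(q-1)$, the two lemmas give a map
\[\log\colon\kappa_n\to\pi_{-1}\cR.\]
It identifies the two descent spectral sequences in this range, and it is injective by Theorem~\ref{thm:source}(2).

\subsection{Differentials and extensions}
\begin{lemma}\label{lem:ell}
For $G=\GG$ or $N$, the Atiyah--Hirzebruch spectral sequence for $\ell^*(BG)$ collapses. In particular, $v$ acts injectively. Moreover,
\[\ell^*(B\GG)=\bigoplus_I\ZZ_p[v]\,\xi_I\ \oplus\ (\gamma),\qquad\ker(\ch)=(\gamma).\]
\end{lemma}
\begin{proof}
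The spectral sequence collapses for $C=C_p\times\ZZ_p^n$, and hence for $N$ by transfer. For $\GG$, the first nonzero differential would take values in the torsion of $H^*(\GG,\ZZ_p)$. This torsion injects into $H^*(C,\ZZ_p)$ by Theorem~\ref{thm:cohomology}(1), so there is no such differential.

Thus $\ell^*(B\GG)$ is $v$-complete and degreewise compact, and its quotient by $v$ is $H^*(\GG,\ZZ_p)$. By successive approximation, it is the sum of the ideal $(\gamma)$ and the span of the $v^j\xi_I$. Proposition~\ref{prop:classes}(2) gives $\ch(\gamma)=0$, since $(1+p)^n\psi$ has no nonzero fixed vector in $H^*(\GG,\QQ_p)[v]$. The classes $\ch(\xi_I)=x_I$ are independent over $\QQ_p[v]$, and the result follows.
\end{proof}

\begin{proposition}\label{prop:onto}
The spectral sequence for $\pi_*\cR$ collapses. If $f\colon\Sigma^{q-1}\ell\to\tau_{[q-1,nq]}S^0_p$ is onto on homotopy groups, then the induced map $\ell^*(B\GG)\to\pi_{q-1-*}\cR$ is onto.
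\end{proposition}
\begin{proof}
Filter both sides by $\tau_{\geq jq-1}$. By Lemma~\ref{lem:unit}(1), the map on $j$th quotients is multiplication by $\alpha_j$ on $H^*(\GG,\ZZ_p)$, up to a unit. This is onto by Theorem~\ref{thm:cohomology}. The source spectral sequence collapses by Lemma~\ref{lem:ell}, so the target does too. Surjectivity follows because the filtration of $\cR$ is finite.
\end{proof}

\begin{proposition}\label{prop:exponent}
The groups $\pi_*\cR$ are killed by $p$.
\end{proposition}
\begin{proof}
Let $\mathrm j$ be the connective cover of the $K(1)$-local sphere. There is a fiber sequence of $\mathrm j$-modules
\[\Sigma^{q-1}\ell\xrightarrow{\ \partial\ }\mathrm j\xrightarrow{\ \iota\ }\ell\xrightarrow{\ \theta\ }\Sigma^q\ell,\qquad v\theta=\psi-1.\]
Since $\tau_{\leq nq}\mathrm j=\tau_{\leq nq}S^0_p$, the map \eqref{eq:unit} makes $\pi_*\cR$ a module over $\mathrm j^*(B\GG)$. The map $\partial$ induces a module map
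\[\bar\partial\colon\ell^*(B\GG)\to\pi_{q-1-*}\cR.\]
It satisfies $\bar\partial\theta=0$, and it is onto by Proposition~\ref{prop:onto}. For any classes $\eta$ and $\eta'$,
\[\bar\partial(\eta')\,\bar\partial(\eta)=\pm\bar\partial\big(\iota\partial(\eta')\,\eta\big)=0.\]
So all products in $\pi_*\cR$ vanish.

The class $v\gamma$ is fixed by $\psi$. Hence it equals $\iota(w)$ for some $w\in\mathrm j^0(B\GG)$. The class $w$ is zero in $H^0(\GG,\ZZ_p)$, so it lifts to $\tau_{\geq1}\mathrm j$ and acts on $\pi_*\cR$ as multiplication by an element of $\pi_0\cR$. Therefore
\begin{equation}\label{eq:killed}
\bar\partial(v\gamma\eta)=0\qquad\text{for all }\eta.
\end{equation}

We now check that $p\bar\partial$ vanishes on both summands in Lemma~\ref{lem:ell}. Since $pc=0$, we can write $p\gamma=v\eta$. Then $\ch(\eta)=0$, so $\eta\in(\gamma)$. By \eqref{eq:killed}, $p\bar\partial$ vanishes on $(\gamma)$.

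Next, $\psi$ fixes $\ch(\xi_I)=x_I$, so $\theta(\xi_I)\in\ker(\ch)=(\gamma)$. For $j\geq1$ we have
\[\theta(v^j\xi_I)=\big((1+p)^{jn}-1\big)\,v^{j-1}\xi_I+(1+p)^{jn}\,v^j\theta(\xi_I).\]
The map $\bar\partial$ kills the left-hand side, and it kills the last term by \eqref{eq:killed}. For $j\leq n$, the integer $(1+p)^{jn}-1$ has $p$-adic valuation one, so $p\bar\partial(v^{j-1}\xi_I)=0$. For $j>n$, the class $\bar\partial(v^{j-1}\xi_I)$ is already zero, because of the truncation.
\end{proof}

\begin{theorem}\label{thm:kappa}
For $G=\GG$ or $N$, the map $J\colon\ell^q(BG)\to\kappa_n^G$ is onto. There are isomorphisms
\[\kappa_n^N\cong H^{q+1}(N,\E_q),\qquad\kappa_n\cong\gr\kappa_n=\bigoplus_{j=1}^{n/2-1}H^{jq+1}(\GG,\E_{jq}).\]
\end{theorem}
\begin{proof}
By naturality of the logarithm, $\log\circ J$ is induced by a map $f$ as in Proposition~\ref{prop:onto}, so it is onto. Since $\log$ is injective, it is an isomorphism and $J$ is onto. Proposition~\ref{prop:onto} gives $\gr\kappa_n$; the terms with $n/2\leq j\leq n$ vanish because $f_{n-1}$ has degree $(n-1)^2$. By Proposition~\ref{prop:exponent}, the filtration splits.

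For $N$, Lemma~\ref{lem:units} and Theorem~\ref{thm:source}(2) give an injection $\kappa_n^N\to H^{q+1}(N,\E_q)$. By Lemmas~\ref{lem:unit}(1) and~\ref{lem:ell}, its composite with $J$ has image $\alpha_1\cdot H^q(N,\ZZ_p)$. Since $q>\mathrm{vcd}(N)$, Corollary~\ref{cor:tate} shows that the target has as a basis the monomials $\alpha_1x_Ic^r$ of degree $q+1$, with $r\in\ZZ$. The class $c$ is invertible in $\tH^*(N,\ZZ_p)=\tH^*(C,\ZZ_p)^{N/C}$. So each $x_Ic^r$ here lies in $\tH^q(N,\ZZ_p)=H^q(N,\ZZ_p)$, and the composite is onto.
\end{proof}

\begin{corollary}\label{cor:main}
With $D_n$ as in Theorem B, we have $\kappa_n^N\cong(\ZZ/p)^{D_n}$ and $\kappa_n\cong(\ZZ/p)^{1+D_n/2}$. All $n/2-1$ summands of $\gr\kappa_n$ are nonzero, and
\[\Pic_n\cong\ZZ_p^2\times\ZZ/(2p^n-2)\times(\ZZ/p)^{1+D_n/2}.\]
\end{corollary}
\begin{proof}
Call a subset of $\{1,3,\dots,2n-1\}$ \emph{balanced} if its sum is divisible by $q$. The rank of $\kappa_n^N$ is the number of balanced subsets, which is $\frac1q\sum_{\zeta^q=1}f_n(\zeta)$. We have $f_n(\zeta)=2^{n/d}$ if $\zeta$ has odd order $d$, or order $2d$ with $d$ even. In the remaining cases $f_n(\zeta)=0$. Each divisor $d$ of $n$ arises from $\varphi(2d)$ roots of unity, so the count is $D_n$.

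By Theorem~\ref{thm:cohomology}, the rank of $H^{jq+1}(\GG,\E_{jq})$ is the coefficient of $z^{jq}$ in $f_{n-1}$, plus $2$ when $j=1$. The two extra classes are $\alpha_1c$ and $\alpha_1x_1x_n$. Since $q\mid n^2$, the complement of a balanced subset is balanced. So exactly $D_n/2$ balanced subsets omit $2n-1$, and one of these is empty. The rank of $\kappa_n$ is therefore $(D_n/2-1)+2$.

The set $\{3,5,\dots,2n-3\}$ is a union of $n/2-1$ pairs with sum $q$, so every summand is nonzero. Finally, the group in \eqref{eq:alg} has no $p$-torsion, so it has no nontrivial extension by an $\FF_p$-vector space. Hence $\varepsilon$ splits.
\end{proof}

\begin{example}
At $p=5$, the group $\kappa_4\cong(\ZZ/5)^3$ is generated by $J(\gamma)$, $J(\xi_1\xi_4)$, and $J(\xi_2\xi_3)$. Thus
\[\Pic_4\cong\ZZ_5^2\times\ZZ/1248\times(\ZZ/5)^3.\]
The first extension problem occurs at $p=7$. There the filtration quotients have rank $4$ in degree $13$ and rank $1$ in degree $25$, and $\kappa_6\cong(\ZZ/7)^5$.
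\end{example}

\end{document}
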